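\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,hyperref}

\newcommand{\K}{\mathrm{K}}
\newcommand{\TC}{\mathrm{TC}}
\renewcommand{\H}{\mathrm{H}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\rel}{\mathrm{rel}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\mon}[1]{^{\langle #1\rangle}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\wt}{\widetilde}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
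\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{On the even $\K$-groups of finite chain rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We compute all even $\K$-groups of $\cO_K/\varpi^n$, for every $p$-adic field $K$ and every $n$.
They are cyclic, and their orders are given by a closed formula.

The formula extends the Dennis--Stein computation of $\K_2$ to all even degrees. It replaces the
even vanishing theorem of Antieau--Krause--Nikolaus by a necessary and sufficient condition, and it
determines the order of every higher $\K$-group of these rings, in particular of $\bZ/p^n$.
\end{abstract}

\tableofcontents

\section{Introduction}

Throughout, $p$ is any prime and $K$ is a finite extension of $\bQ_p$ with ring of integers
$\cO=\cO_K$, uniformizer $\varpi$, ramification index $e$, and residue field $k=\bF_q$. We write
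$R=\cO/\varpi^n$ with $n\geq 1$.

Two numbers are attached to an integer $m\geq 1$. The first, $\omega(m)=\omega_K(m)$, is the largest
$s$ such that the absolute Galois group of $K$ acts trivially on $\mu_{p^s}^{\otimes m}$. The second
does not depend on $K$:
\[
  c(m)=\min_{j\geq 0}\left(j+\frac{m}{p^j(p-1)}\right).
\]
Passing from $j$ to $j+1$ changes the expression by $1-m/p^{j+1}$, so the minimum is attained at
$j=\lfloor\log_pm\rfloor$.

\subsection{Results}

Antieau, Krause, and Nikolaus~\cite{AKN} gave an algorithm which computes any single $\K$-group of
$R$. They also proved that $\K_{2m}(R)=0$ as soon as
\[
  m\geq\frac{p}{p-1}\left(\frac{p}{p-1}\bigl(p^{\lceil n/e\rceil}-1\bigr)
  -p^{\lceil n/e\rceil}\bigl(\lceil\tfrac ne\rceil-\tfrac ne\bigr)\right).
\]
Below this bound the even groups had to be computed one at a time. Our main theorem gives all of them.

\begin{theorem}[The even $\K$-groups]\label{thm:main}
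For all $K$, $n\geq 1$, and $m\geq 1$, the map $\K_{2m}(\cO_K;\bZ_p)\to\K_{2m}(\cO_K/\varpi^n)$ is
surjective, and
\[
  \K_{2m}(\cO_K/\varpi^n)\cong\bZ/p^{t(m)},\qquad\text{where}\qquad
  t(m)=\min\Bigl\{\omega_K(m),\ \max\bigl\{0,\bigl\lfloor\tfrac ne-c(m)\bigr\rfloor\bigr\}\Bigr\}.
\]
\end{theorem}

The first consequence is the exact form of even vanishing.

\begin{corollary}[Sharp even vanishing]\label{cor:vanishing}
For $m\geq1$, the group $\K_{2m}(\cO_K/\varpi^n)$ is non-zero if and only if $[K(\mu_p):K]$ divides
$m$ and
\[
  m\leq(p-1)\max_{j\geq0}\,p^j\bigl(\tfrac ne-1-j\bigr).
\]
\end{corollary}

The second was known in closed form only where the even groups had been determined.

\begin{corollary}[The odd orders]\label{cor:orders}
For every $i\geq 2$, the group $\K_{2i-1}(\cO_K/\varpi^n)$ has order
$(q^i-1)\,q^{i(n-1)}\,p^{t(i-1)}$.
\end{corollary}

The orders are new already for $K=\bQ_p$, where the formula reads as follows.

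\begin{corollary}\label{cor:zpn}
Let $m\geq1$. If $p-1\nmid m$, then $\K_{2m}(\bZ/p^n)=0$. If $m=(p-1)a$, then $\K_{2m}(\bZ/p^n)$ is
cyclic of order $p^t$ with
\[
  t=\min\bigl\{\omega,\ \max\{0,\,n-1-\lceil\log_pa\rceil\}\bigr\},
\]
where $\omega=2+v_2(m)$ if $p=2$ and $m$ is even, and $\omega=1+v_p(m)$ otherwise.
\end{corollary}

\begin{example}
Corollary~\ref{cor:zpn} agrees with every even entry of the machine computations
in~\cite[App.~A]{AKN}. For instance, it gives $\K_4(\bZ/32)\cong\bZ/8$ and
$\K_{24}(\bZ/3^5)\cong\bZ/9$. Beyond those tables, it gives $\K_{84}(\bZ/7^7)\cong\bZ/49$.
For a ramified example, take $R=\bZ_2[\sqrt{-1}]/\varpi^7$. Then $\K_2(R)\cong\bZ/4$ and
$\K_4(R)\cong\K_6(R)\cong\bZ/2$, and all higher even groups vanish.
\end{example}

\begin{remark}
We determine the orders of the odd groups, but not their decomposition into cyclic summands. For
that one still needs the algorithm of~\cite{AKN}.
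\end{remark}

\subsection{History}

The case $n=1$ is due to Quillen~\cite{Q}, and the case $n\leq e$, where $R\cong\bF_q[z]/z^n$, to
Hesselholt and Madsen~\cite{HM}. In these cases $t(m)=0$. The case $m=1$ of Theorem~\ref{thm:main},
where $c(1)=\frac1{p-1}$, is the theorem of Dennis and Stein~\cite{DS}; our proof does not use it.
Brun~\cite{Brun} and Angeltveit~\cite{Ang} treated unramified rings in degrees up to about $2p$.
Angeltveit also found the ratio of the orders of consecutive $\K$-groups in the unramified case, and
this was extended to all $K$ in~\cite{AKN}.

The closest earlier results concern $\bZ/p^n$. Hahn, Levy, and Senger~\cite{HLS} proved that
$\K_{2m}(\bZ_p)\to\K_{2m}(\bZ/p^n)$ is surjective, so that the target is cyclic. Krause and
Senger~\cite{KS} then showed, for $n\geq2$, that $\K_{2m}(\bZ/p^n)\neq0$ exactly when $p-1\mid m$ and
$m\leq(p-1)p^{n-2}$. They remark that their argument extends to $W(k)/p^n$. This is the unramified
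case of Corollary~\ref{cor:vanishing}. Both proofs work modulo $p$, and neither gives the order of
the cyclic group or treats ramified fields.

We work with the descent complex of~\cite{AKN}, which builds on Liu and Wang~\cite{LW}, and we take
two ideas from the papers just mentioned. The first is from the crystallinity theorem of~\cite{HLS}:
the map from the cohomology of $\cO$ to that of $R$ should split after killing a power of $p$ and a
power of a Bott class. That theorem splits $\bZ_p\to\bZ/p^n$ modulo $(p^s,v_1^{p^a})$ when
$n\geq s(a+2)$ and $a\geq s-1$. Section~\ref{sec:lower} constructs by hand a splitting on $\H^2$
which in this situation needs only $n\geq s+a+1$. The second idea is from~\cite{KS}: a class can be
killed by moving it up the Nygaard filtration with the divided Frobenius, and the connection can be
avoided by writing the generator of $\H^2$ as a product. Section~\ref{sec:upper} carries this out
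modulo $p^s$ over a perfect prism and comes back down with a transfer. The operator $C$ of
Section~\ref{sec:cartier} is modelled on the classical Cartier operator and on Fontaine's $\psi$.

\paragraph{Organization.} Section~\ref{sec:strategy} states the results we quote and derives a
presentation of $\K_{2m}(R)$. Section~\ref{sec:surj} proves surjectivity. Sections~\ref{sec:lower}
and~\ref{sec:upper} bound the order from below and from above, and Section~\ref{sec:proofs} deduces
the statements of the introduction.

\section{Strategy}\label{sec:strategy}

From now on $m\geq1$ is fixed, $i=m+1$, and $j=\lfloor\log_pm\rfloor$. Thus $p^j\leq m<p^{j+1}$, and
for an integer $s$,
\begin{equation}\label{eq:threshold}
  \frac ne\geq s+c(m)\quad\Longleftrightarrow\quad p^j\bigl(n-(s+j)e\bigr)\geq\frac{em}{p-1}.
\end{equation}
The letter $S$ stands for either $\cO$ or $R$.

\subsection{General reductions}

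Let $\bZ_p(i)(S)$ be the syntomic complexes of~\cite{BMS}. Up to shift, they are the graded pieces of
the multiplicative motivic filtration on $\TC(S;\bZ_p)$. They carry a second filtration $\F$, induced
by the $\varpi$-adic filtration on $S$.

\begin{proposition}[{\cite[Cors.~2.2, 2.3, 2.5, 2.13, 2.16, Rem.~2.17]{AKN}}]\label{prop:reductions}
The group $\K_{2m}(R)$ is a finite $p$-group. The cyclotomic trace identifies $\K_*(R;\bZ_p)$ with
$\TC_*(R;\bZ_p)$ in non-negative degrees. The syntomic cohomology of $S$ lies in degrees at most $2$,
and $\K_{2m}(S;\bZ_p)\cong\H^2(\bZ_p(i)(S))$ naturally. Finally, $\F^{\geq in}\bZ_p(i)(R)\simeq0$.
\end{proposition}

For a unit $u$, let $[u]\in\H^1(\bZ_p(1))$ be its Kummer class. Up to a universal unit, this class
detects the trace of $u\in\K_1$~\cite[Prop.~7.17]{BMS}.

\begin{proposition}\label{prop:etale}
The multiplicative comparison map $\bZ/p^s(a)(\cO)\to\mathrm{R}\Gamma(K,\mu_{p^s}^{\otimes a})$ is an
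equivalence for $a\geq2$, and an isomorphism on $\H^0$ for $a=1$. Moreover,
$\H^2(\bZ/p^s(1)(\cO))=0$, and $\H^2(\bZ_p(i)(\cO))$ is cyclic of order $p^{\omega(m)}$.
\end{proposition}

\begin{proof}
By~\cite[Thm.~1.8]{BM}, the corresponding map of complexes of \'etale sheaves on
$\operatorname{Spec}\cO$ is an isomorphism in degrees $<a$ and injective in degree $a$, and its source
lives in degrees $\leq a$. Its target lives in degrees $\leq1$, since the maximal unramified extension
of $K$ has cohomological dimension $1$. This gives the first claim. In weight $1$, syntomic cohomology
is flat cohomology of $\mu_{p^s}$~\cite[Prop.~8.4.14]{BL}, and $\cO$ has trivial Picard and Brauer
groups. The last claim is local Tate duality.
\end{proof}

\subsection{The descent complex}\label{sec:descent}

Let $A^r=W(k)\llbracket z_0,\ldots,z_r\rrbracket$, with $\delta(z_a)=0$ and $z_a\mapsto\varpi$. Write
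$A=A^0$ and $z=z_0$. Let $d=d(z)$ be the Eisenstein polynomial of $\varpi$, scaled so that $d(0)=p$.
We fix a factorization
\[
  d=V\cdot(p-Uz^e),\qquad U,V\in A^\times .
\]

Let $P^r_S$ be the $\F$-completed prismatic cohomology of $S$ relative to $A^r$. Let $D^r_S$ be its
Frobenius twist, for which $\F$-completion and Nygaard completion agree~\cite[Thm.~2.20]{AKN}. Since
$\varphi$ is finite free on $A^r$,
\[
  D^r_S=A^r\otimes_{\varphi,A^r}P^r_S.
\]
Put $w(y)=1\otimes y$ and $\varphi_\rel(a\otimes y)=a\varphi(y)$, and let
$\varphi_l=d^{-l}\varphi_\rel\colon\N^{\geq l}D^r_S\to P^r_S$. We have $P^0_\cO=D^0_\cO=A$ and
$\N^{\geq l}D^0_\cO=d^lA$. We regard degree $1$ as an algebra over degree $0$ through $z\mapsto z_0$,
and write $\eta$ for the other coface, $z\mapsto z_1$. We use the following facts from~\cite{AKN}.

\begin{enumerate}
\item[(A)] (Lem.~3.6, Rem.~3.7, Prop.~3.33.) The rings $P^r_S$ are completed prismatic envelopes:
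$P^1_\cO$ is obtained from $A^1$ by adjoining $b=(z_1-z_0)/d$, and $P^r_R$ from $P^r_\cO$ by adjoining
$x=z^n/d$, as $\delta$-rings. One has $\delta^u(x)^p\in A\cdot\delta^{u+1}(x)$. For $l=\sum l_up^u$
with $0\leq l_u<p$, put $x\mon l=\prod\delta^u(x)^{l_u}$, and define $b\mon l$ likewise. Then
\[
  P^0_R=\prod_{0\leq a<n,\ l\geq0}W(k)\,z^ax\mon l,\qquad P^1_S=\prod_{l\geq0}P^0_S\,b\mon l,
\]
where $z^ax\mon l$ has $\F$-weight $a+nl$ and $b\mon l$ has $\F$-weight $l$.

\item[(B)] (Cor.~3.23, Lem.~3.26, Prop.~3.34.) There are elements $f_u\in\N^{\geq p^u}D^0_R$ and
$g_u\in\N^{\geq p^u}D^1_\cO$ with $f_0=z^n$, $g_0=z_1-z_0$, $\varphi_{p^u}(f_u)=\delta^u(x)$, and
$\varphi_{p^u}(g_u)=\delta^u(b)$. Moreover $w(\delta^u(x))\in A^\times\cdot f_{u+1}$. The monomials
$f\mon l=\prod f_u^{l_u}$ and $g\mon l=\prod g_u^{l_u}$ give product decompositions of $D^0_R$ and
$D^1_S$ as in (A), with the same weights. The elements $d^{\max(a'-l,0)}z^af\mon l$ with $a<n$ form a
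topological $W(k)$-basis of $\N^{\geq a'}D^0_R$.

\item[(C)] (Thm.~2.22, Prop.~4.24, Lems.~4.39 and~4.40, Thm.~5.12.) Trivialize the Breuil--Kisin
twists by the orientation attached to $d(z_0)$. In weight $a$, the coface $\eta$ then becomes
$\eta_a=\gamma^a\eta$ on $P^0_S$ and $\eta_a=w(\gamma)^a\eta$ on $D^0_S$, for a unit
$\gamma\in P^1_\cO$. The complex $\bZ_p(a)(S)$ is the fiber of
\[
  \can-w\varphi_a\colon\Tot\N^{\geq a}D^\bullet_S\{a\}\longrightarrow\Tot D^\bullet_S\{a\},
\]
compatibly with $\F$. The map $w\colon\Tot P^\bullet_S\{a\}\to\Tot D^\bullet_S\{a\}$ is an equivalence.

\item[(D)] (Lems.~4.43 and~4.55--4.57.) Let $\theta\colon P^1_S\to P^0_S$ be the coefficient of
$b\mon1$, and let $\theta\colon D^1_S\to D^0_S$ be the coefficient of $g\mon1$. Put
$\nabla=\theta\circ(\eta_a-1)$. Then $(\mathrm{id},\theta)$ is a quasi-isomorphism from the cochain
complexes of $P^\bullet_S\{a\}$, $D^\bullet_S\{a\}$, and $\N^{\geq a}D^\bullet_S\{a\}$ to the two-term
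complexes
\[
  P^0_S\xrightarrow{\nabla}P^0_S,\qquad D^0_S\xrightarrow{\nabla}D^0_S,\qquad
  \N^{\geq a}D^0_S\xrightarrow{\nabla}\N^{\geq a-1}D^0_S .
\]
It is a filtered quasi-isomorphism if $\F$ is shifted by one on the second terms. The map $\theta$
commutes with $\can$ and with $\cO\to R$, and $\theta\varphi_a=\varphi_{a-1}\theta$.

\item[(E)] (Lem.~4.53.) Let $\Delta\colon D^1_S\to D^2_S=D^1_S\widehat\otimes_{\eta,D^0_S}D^1_S$ be the
middle coface. Then $\nabla_\theta=(1\otimes\theta)\Delta$ is a continuous $D^0_S$-linear surjection
$D^1_S\to D^1_S$ with kernel $D^0_S$.
\end{enumerate}

By (A) and (B), these rings have no $p$-torsion and no $d$-torsion. As $k$ is finite, they are also
compact, so finitely generated ideals are closed. By (D), $\theta$ restricts to a bijection from the
$1$-cocycles of each of the three complexes onto the second term of the corresponding two-term complex.
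The same holds modulo $p^s$. We write $\theta^{-1}$ for the inverse bijection.

\subsection{A Cartier operator}\label{sec:cartier}

The Frobenius on the second terms in (D) is defined in~\cite{AKN} only by transport of structure. We
replace it by an inverse for which there is a formula.

Let $\varepsilon\colon D^1_S\to D^0_S$ be the codegeneracy. By (E), $\nabla_\theta$ maps
$\ker\varepsilon$ bijectively onto $D^1_S$. Let $\sigma$ be the inverse of this bijection. It is
$D^0_S$-linear, continuous by compactness, and compatible with $\cO\to R$.

\begin{lemma}\label{lem:sigma}
In $D^\bullet_S\{i\}$, one has $\theta^{-1}(y)=\sigma(\eta_i(y))$ for all $y\in D^0_S$.
\end{lemma}

\begin{proof}
A $1$-cocycle $c$ satisfies $(\eta_i\otimes1)(c)-\Delta(c)+c\otimes1=0$. Applying the degeneracy
$D^2_S\to D^0_S$ gives $\varepsilon(c)=0$. Applying $1\otimes\theta$ gives
$\nabla_\theta(c)=\eta_i(\theta(c))$, because $\theta(1)=0$.
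\end{proof}

We have $D^r_S=\bigoplus z_0^{a_0}\cdots z_r^{a_r}\,w(P^r_S)$, summed over $0\leq a_0,\ldots,a_r<p$.
Let $\pr\colon D^r_S\to P^r_S$ be the component of the monomial $1$. Cofaces send $1$ to $1$ and the
other monomials in this sum to monomials other than $1$. Hence $\pr$ is a map of cochain complexes, in
every weight. Since $\pr\circ w=\mathrm{id}$, it is inverse to $w$ on cohomology, by (C). Define
\[
  C=\theta\circ\pr\circ\sigma\circ\eta_i\colon D^0_S\longrightarrow P^0_S .
\]

\begin{proposition}\label{prop:presentation}
Let $\ell_S\colon P^0_S\to\H^2(\bZ_p(i)(S))$ send $y$ to the boundary of the class of the cocycle
$w(\theta^{-1}y)$. Then $\ell_S$ is natural for $\cO\to R$ and induces an isomorphism
\[
  P^0_S\big/\bigl(\nabla P^0_S+(C-\varphi_m)\N^{\geq m}D^0_S\bigr)\cong\H^2(\bZ_p(i)(S)).
\]
\end{proposition}

\begin{proof}
By (C) and (D), the right side is the cokernel of $\can-w\varphi_i$ on $\H^1$. After composing with
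the isomorphism $\pr$, it is the cokernel of
\[
  \pr\circ\can-\varphi_i\colon\H^1(\N^{\geq i}D^\bullet_S\{i\})\to\H^1(P^\bullet_S\{i\}).
\]
Transport this map along $\theta$, using (D) and Lemma~\ref{lem:sigma}.
\end{proof}

\section{Surjectivity}\label{sec:surj}

We filter the envelopes by degree in $x$. Put
\[
  G_l=\sum_{a\leq l}A\,x\mon a\subseteq P^0_R,\qquad G^1_l=G_l\cdot P^1_\cO\subseteq P^1_R,
\]
\[
  \wt G_l=A\cdot w(G_l)\subseteq D^0_R,\qquad \wt G^1_l=w(G_l)\cdot D^1_\cO\subseteq D^1_R .
\]

\begin{lemma}\label{lem:degree}
For all $l\geq0$, one has $C(\wt G_l)\subseteq G_l$ and $f\mon l\in\wt G_{\lfloor l/p\rfloor}$.
\end{lemma}

\begin{proof}
Give $\delta^u(x)$ degree $p^u$. The relations $\delta^u(x)^p\in A\cdot\delta^{u+1}(x)$ rewrite any
monomial of degree $l$ as an $A$-multiple of $x\mon l$. So $G^1_aG^1_l\subseteq G^1_{a+l}$, and the
sum and product formulas for $\delta$ give $\delta(G^1_l)\subseteq G^1_{pl}$. Now
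\[
  \eta(x)=\frac{z_1^n}{d(z_1)}=\frac{d(z_0)}{d(z_1)}\left(x+b\,\frac{z_1^n-z_0^n}{z_1-z_0}\right)
\]
lies in $G^1_1$, since $d(z_0)/d(z_1)$ is a unit of $P^1_\cO$. As $\eta$ is a map of $\delta$-rings, it
follows that $\eta(G_l)\subseteq G^1_l$, and hence that $\eta_i(\wt G_l)\subseteq\wt G^1_l$.

The map $\sigma$ is $D^0_R$-linear and preserves the image of $D^1_\cO$, so it preserves $\wt G^1_l$.
From $\pr(w(y)y')=y\,\pr(y')$ we get $\pr(\wt G^1_l)\subseteq G^1_l$. Finally,
$\theta(G^1_l)\subseteq G_l$ by $P^0_R$-linearity. This proves the first claim.

The second claim follows from $f_0\in A$ and $f_{u+1}\in A\cdot w(\delta^u(x))$.
\end{proof}

\begin{theorem}\label{thm:surj}
The map $\H^2(\bZ_p(i)(\cO))\to\H^2(\bZ_p(i)(R))$ is surjective.
\end{theorem}

\begin{proof}
We must show that $\ell_R(A)=\ell_R(P^0_R)$. By (A), $P^0_R=G_m+\F^{\geq in}P^0_R$. For
$y\in\F^{\geq in}P^0_R$, the cocycle $w(\theta^{-1}y)$ lies in $\F^{\geq in}$. So $\ell_R(y)$ comes
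from $\H^2(\F^{\geq in}\bZ_p(i)(R))$, which vanishes by Proposition~\ref{prop:reductions}.

Let $1\leq l\leq m$ and $a\in A$. The element $f=a\,d^{m-l}f\mon l$ lies in $\N^{\geq m}D^0_R$, and
$\varphi_m(f)=a\,x\mon l$. Proposition~\ref{prop:presentation} and Lemma~\ref{lem:degree} give
\[
  \ell_R(a\,x\mon l)=\ell_R(Cf)\in\ell_R(G_{\lfloor l/p\rfloor}).
\]
By induction on $l$, we conclude that $\ell_R(G_m)=\ell_R(G_0)=\ell_R(A)$.
\end{proof}

\section{The lower bound}\label{sec:lower}

In this section we prove the following statement by extending $\ell_\cO$ modulo $p^s$ from $A$ to
$P^0_R$.

\begin{theorem}\label{thm:lower}
If $1\leq s\leq\omega(m)$ and $\frac ne\geq s+c(m)$, then
$\H^2(\bZ_p(i)(\cO))/p^s\to\H^2(\bZ_p(i)(R))/p^s$ is injective.
\end{theorem}

\subsection{The Bott class}

For $1\leq s\leq\omega(m)$, the group $\H^0(\bZ/p^s(m)(\cO))$ is cyclic of order $p^s$ by
Proposition~\ref{prop:etale}. By (C) it is a subgroup of $d^mA/p^sd^mA$. Choose a generator $v$ and
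represent it by $d^m\nu$ with $\nu\in A$.

\begin{lemma}\label{lem:bott}
\begin{enumerate}
\item[(a)] Modulo $p^s$, one has $\varphi(\nu)\equiv d^m\nu$ in $A$ and $\eta_m(\nu)\equiv\nu$ in
$P^1_\cO$.
\item[(b)] The image of $\nu$ in $k\llbracket z\rrbracket$ has valuation $em/(p-1)$.
\item[(c)] $\ell_\cO(\nu A)\subseteq p^s\H^2(\bZ_p(i)(\cO))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) says that $\can(v)=w\varphi_m(v)$ and that $\nu=\varphi_m(v)$ is a $0$-cocycle.

Since $p^{s-1}v\neq0$, the element $\nu$ is non-zero modulo $p$. As $d$ has valuation $e$ modulo $p$,
the first congruence gives (b).

For (c), let $y\in A$, and let $c$ be the $1$-cocycle of $P^\bullet_\cO\{1\}$ with $\theta(c)=y$.
Modulo $p^s$, the product $\nu c$ is a $1$-cocycle of $P^\bullet_\cO\{i\}$ with $\theta(\nu c)=\nu y$.
So $\ell_\cO(\nu y)$ reduces modulo $p^s$ to the boundary of $w(\nu c)=\can(v)\,w(c)$. This boundary
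lies in $v\cdot\H^2(\bZ/p^s(1)(\cO))$, which is zero by Proposition~\ref{prop:etale}.
\end{proof}

For $r=0,1$, put
\[
  J^r=(p^s,\nu)P^r_\cO,\qquad\wt J^r=(p^s,\varphi(\nu))D^r_\cO=A^r\otimes_{\varphi,A^r}J^r .
\]
By Lemma~\ref{lem:bott}(a), $\eta_i$ carries $J^0$ into $J^1$ and $\wt J^0$ into $\wt J^1$. The maps
$\theta$, $\sigma$, and $\pr$ also respect these ideals, by linearity. So $\nabla$ descends to
$A/J^0$, and $C$ descends to a map $A/\wt J^0\to A/J^0$. Note also that $d^mJ^0\subseteq\wt J^0$.

\subsection{A retraction}

Assume now the hypotheses of Theorem~\ref{thm:lower}, and put
\[
  h=s-1+j,\qquad N=n-(h+1)e .
\]
By~\eqref{eq:threshold}, $Np^j\geq em/(p-1)$; in particular $N\geq1$. For $r=0,1$, let
$\fa^r\subseteq P^r_\cO$ be the ideal generated by the elements $p^{h-a}M^{p^a}$, where $0\leq a\leq h$
and $M$ runs over the monomials of degree $N$ in $z_0,\ldots,z_r$. Let $\fb\subseteq A$ be the ideal
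generated by the elements $p^{h+1-a}z^{Np^a}$ with $0\leq a\leq h+1$.

\begin{lemma}\label{lem:ideals}
The ideals $\fa^r$ and $\fb$ are stable under $\delta$. Moreover, $\fa^r\subseteq J^r$ and
$\fb\subseteq\fa^0\cap\wt J^0$.
\end{lemma}

\begin{proof}
For a monomial $M$ we have $\delta(M)=0$, and $\delta(p^aM)=(p^{a-1}-p^{ap-1})M^p$ for $a\geq1$. This
gives stability.

Consider a generator $p^{h-a}M^{p^a}$ of $\fa^r$. If $a<j$, it is divisible by $p^s$. Otherwise write
$a=j+l$. Since $z_1=z_0+db\in(p,z)$, Lemma~\ref{lem:bott}(b) gives
$M^{p^j}\in(p,z^{Np^j})\subseteq(p,\nu)$. So modulo $\nu$ the generator is divisible by
$p^{s-1-l+p^l}$, and hence by $p^s$.

The inclusion $\fb\subseteq\fa^0$ is clear. The generator $p^{h+1}z^N$ of $\fb$ is divisible by $p^s$,
and the other generators lie in $\varphi(\fa^0)\subseteq\wt J^0$.
\end{proof}

\begin{construction}\label{const:retraction}
Let $\mathfrak c\subseteq P^r_\cO$ be a closed $\delta$-ideal, and let $y\in zA$ satisfy
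$dy\equiv z^n$ modulo $\mathfrak c$. By the presentation of the envelope, $x\mapsto y$ defines a map
of $\delta$-$P^r_\cO$-algebras $P^r_R\to P^r_\cO/\mathfrak c$. The map exists on the $\F$-completion and
is continuous because $\delta^u(y)\in z^{p^u}A$.

We apply this to truncations of the Laurent expansion of $z^n/d$. For $0\leq a\leq h+1$, put
\[
  y_a=-V^{-1}\sum_{l=0}^{a-1}p^lU^{-l-1}z^{n-(l+1)e}\in zA,\qquad\text{so that}\qquad
  z^n-dy_a=p^aU^{-a}z^{n-ae}.
\]
Then $z^n-dy_h\in\fa^0$ and $z^n-dy_{h+1}\in\fb$. We obtain maps of $\delta$-rings
\[
  \rho^r\colon P^r_R\to P^r_\cO/\fa^r,\quad x\mapsto y_h,\qquad\qquad
  \rho^+\colon P^0_R\to A/\fb,\quad x\mapsto y_{h+1}.
\]
Since $y_{h+1}-y_h\in p^hz^NA\subseteq\fa^0$, the map $\rho^+$ lifts $\rho^0$. Reducing $\rho^r$
modulo $J^r$ and extending scalars along $\varphi$ gives ring maps
\[
  \rho\colon P^r_R\to P^r_\cO/J^r,\qquad\wt\rho\colon D^r_R\to D^r_\cO/\wt J^r .
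\]
\end{construction}

\begin{lemma}\label{lem:horizontal}
One has $\rho\nabla=\nabla\rho$ on $P^0_R$ and $\rho\,C=C\wt\rho$ on $D^0_R$.
\end{lemma}

\begin{proof}
We first show that $\rho^1\eta=\eta\rho^0$. Both sides are continuous maps of $\delta$-rings which
agree on $A$, so it suffices to check that $\rho^1$ kills $\eta(x-y_h)$. Put $\tau(z)=U^{-h}z^{N+e}$,
so that $x-y_h=p^h\tau(z_0)/d(z_0)$. Then
\[
  \eta(x-y_h)=\frac{d(z_0)}{d(z_1)}\left((x-y_h)+p^h\,b\,\frac{\tau(z_1)-\tau(z_0)}{z_1-z_0}\right).
\]
The map $\rho^1$ kills $x-y_h$. The divided difference lies in
$(z_0,z_1)^{N+e-1}\subseteq(z_0,z_1)^N$, so the second summand lies in $\fa^1$. This proves the claim.

It follows that $\rho$ and $\wt\rho$ commute with $\eta_i$. By construction,
$\rho\circ\pr=\pr\circ\wt\rho$. In degree $1$, the maps $\rho$ and $\wt\rho$ act coefficientwise in the
bases $b\mon l$ and $g\mon l$, so they commute with $\theta$. Finally, $\wt\rho$ commutes with
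$\sigma$, because $\sigma$ is continuous and $D^0_R$-linear and each $\sigma(g\mon l)$ comes from
$D^1_\cO$.
\end{proof}

\begin{lemma}\label{lem:nygaard}
For $f\in\N^{\geq m}D^0_R$, one has $\wt\rho(f)=d^m\rho(\varphi_mf)$ in $A/\wt J^0$.
\end{lemma}

\begin{proof}
We compute modulo $\wt J^0$, which contains $\fb$ and $\varphi(J^0)$. For $a\in A$ and $y\in P^0_R$,
\[
  \rho^+\bigl(\varphi_\rel(a\otimes y)\bigr)=a\,\varphi(\rho^+y)\equiv a\,\varphi(\rho y)
  =\wt\rho(a\otimes y).
\]
Thus $\wt\rho(f)\equiv\rho^+(\varphi_\rel f)=d^m\rho^+(\varphi_mf)$. Now use that $\rho^+$ lifts $\rho$
and that $d^mJ^0\subseteq\wt J^0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
By Lemma~\ref{lem:bott}(c), $\ell_\cO$ induces a map $\bar\ell\colon A/J^0\to\H^2(\bZ_p(i)(\cO))/p^s$.
The composite $\bar\ell\rho$ kills $\nabla P^0_R$ by Lemma~\ref{lem:horizontal}.

Let $f\in\N^{\geq m}D^0_R$, and let $a\in A$ lift $\rho(\varphi_mf)$. By Lemmas~\ref{lem:horizontal}
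and~\ref{lem:nygaard},
\[
  \rho(Cf-\varphi_mf)\equiv C(d^ma)-a=(C-\varphi_m)(d^ma)\pmod{J^0},
\]
and $\ell_\cO$ kills the right side. By Proposition~\ref{prop:presentation}, $\bar\ell\rho$ therefore
descends to $\H^2(\bZ_p(i)(R))/p^s$. Since $\rho$ is the quotient map on $A$, this gives a left inverse
to the map in the theorem.
\end{proof}

\section{The upper bound}\label{sec:upper}

\begin{theorem}\label{thm:upper}
If $s\geq1$ and $\frac ne<s+c(m)$, then $p^{s-1}\K_{2m}(R)=0$.
\end{theorem}

Let $L/K$ be a finite extension of degree prime to $p$. The ring $\cO_L/\varpi^n\cO_L$ is free over $R$
of rank $[L:K]$. By the transfer, the $p$-group $\K_{2m}(R)$ injects into
$\K_{2m}(\cO_L/\varpi^n\cO_L)$. The ratio $n/e$ is the same for both rings. So we may adjoin $\mu_p$
when $p$ is odd and a cube root of $\varpi$ when $p=2$. For the rest of this section we therefore assume
\[
  \mu_p\subset K\qquad\text{and}\qquad e\geq2 .
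\]
Then $e'=pe/(p-1)$ is an integer divisible by $p$.

\subsection{A generating symbol}

Write $\Phi=w\varphi_m$, so that $\Phi(y)=\varphi(y)/\varphi(d)^m$. Projection to cosimplicial degree
$0$ in (C) maps $\bZ_p(m)(\cO)$ to the relative syntomic complex $\bZ_p(m)(\cO/A)$, which is
$1-\Phi\colon d^mA\to A$.

\begin{lemma}\label{lem:symbol}
There is a class $\alpha\in\H^1(\bF_p(m)(\cO))$ such that
\begin{enumerate}
\item[(a)] $\alpha\cdot[1-\varpi]$ is non-zero in $\H^2(\bF_p(i)(\cO))$, and
\item[(b)] the image of $\alpha$ in $\H^1(\bF_p(m)(\cO/A))$ is represented by an element of
$z^{me'-1}A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $(-,-)$ for the $p$th Hilbert symbol. There is a unit $u_0\in1+\varpi^{e'}\cO^\times$ such that
$K(u_0^{1/p})/K$ is unramified of degree $p$. It pairs trivially with units, and $(u_0,\varpi)\neq1$
\cite[Chs.~I and~IV]{FV}. Write $u_0=1-a\varpi$, so that $a$ has valuation $e'-1$, and put $u=1-a$.
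Expanding the Steinberg relation for
\[
  \frac{1-a}{u_0}+\frac{a(1-\varpi)}{u_0}=1
\]
gives $(u,1-\varpi)=(u_0,a)=(u_0,\varpi)^{e'-1}\neq1$. Let $\beta$ generate $\H^0(\bF_p(1)(\cO))$ and
put $\alpha=\beta^{m-1}[u]$. Then (a) follows from Proposition~\ref{prop:etale}.

For (b), let $y\in A$ represent the image of $[u]$ in $\H^1(\bZ_p(1)(\cO/A))$. Put $n_0=e'-1$ and
$R_0=\cO/\varpi^{n_0}$. Since $u$ maps to $1$ in $R_0$, the image of $y$ in $D^0_{R_0}$ lies in
$(1-w\varphi_1)\N^{\geq1}D^0_{R_0}$. By (B), $D^0_{R_0}/\F^{\geq n_0}=A/z^{n_0}$ and
$\N^{\geq1}D^0_{R_0}=dA+\F^{\geq n_0}\N^{\geq1}D^0_{R_0}$. As $w\varphi_1$ preserves $\F^{\geq n_0}$,
we get $y\in(1-w\varphi_1)(dA)+z^{n_0}A$. So we may take $y\in z^{e'-1}A$.

By Lemma~\ref{lem:bott}(b) in weight $1$, $\can(\beta)\in k\llbracket z\rrbracket$ has valuation
$e+e/(p-1)=e'$. The class $\alpha$ is represented by $\can(\beta)^{m-1}y$, which proves (b).
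\end{proof}

\subsection{A computation over a perfect prism}

Let $A_\infty$ be the $(p,z)$-completion of $W(k)[z^{1/p^\infty}]$, so that $(A_\infty,(d))$ is a
perfect prism. Put
\[
  R_r=R[X]/(X^{p^r}-\varpi),\qquad R_\infty=\varinjlim_rR_r=A_\infty/(d,z^n).
\]
The ring $R_\infty$ is quasiregular semiperfectoid. Let $D_\infty$ be its Nygaard-completed
Frobenius-twisted prismatic cohomology relative to $A_\infty$, a discrete ring which receives a map
from $D^0_R$. Absolute and relative cohomology agree over a perfect prism~\cite[\S5.6]{BL}. Hence
$\bZ_p(m)(R_\infty)$ is the complex $1-\Phi\colon\N^{\geq m}D_\infty\to D_\infty$, and the map
$\bZ_p(m)(\cO)\to\bZ_p(m)(R_\infty)$ factors through $\bZ_p(m)(\cO/A)$.

For elements of $D_\infty$ or $A_\infty$, write $y\sim y'$ if $y-y'$ maps into
$(1-\Phi)\N^{\geq m}D_\infty+p^sD_\infty$.

\begin{proposition}\label{prop:perfect}
If $\frac ne<s+c(m)$, then $y\sim0$ for every $y\in p^{s-1}z^{me'-1}A_\infty$.
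\end{proposition}

\begin{proof}
Let $B=A_\infty[1/z]^\wedge_p$. All $\varphi^r(d)$ are units in $B$, and
$A_\infty\cap p^sB=p^sA_\infty$. Define an additive map $\Psi\colon B\to B$ by
$\Psi(y)=d^m\varphi^{-1}(y)$. It preserves $A_\infty$. For $y\in A_\infty$, the element $\Psi(y)$ maps
into $\N^{\geq m}D_\infty$ and $\Phi(\Psi(y))=y$, so
\begin{equation}\label{eq:psi}
  \Psi(y)\sim y\qquad(y\in A_\infty).
\end{equation}

\emph{Step 1.} For $a\geq1$, put $\fM_a=z^{me'+a}(p,z^e)^{s-1}A_\infty$. We show that $y\sim0$ for all
$y\in\fM_1$.

In $B$, the element $\varphi(d)^{-m}$ is $z^{-pem}$ times a power series in $pz^{-pe}$ with
coefficients in $A$. Multiplication by $pz^{-pe}$ preserves $(p,z^{pe})^{s-1}A_\infty+p^sB$, and
$pme'-pem=me'$. Therefore
\[
  \varphi(\fM_a)/\varphi(d)^m\subseteq\fM_{pa}+p^sB .
\]
Starting from $y_0=y$, choose $y_{l+1}\in\fM_{p^{l+1}}$ congruent to $\varphi(y_l)/\varphi(d)^m$ modulo
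$p^sB$. Then $\Psi(y_{l+1})\equiv y_l$ modulo $p^sA_\infty$. The sum $Y=\sum_{l\geq1}y_l$ converges in
$A_\infty$, and $\Psi(Y)-Y\equiv y$ modulo $p^s$. So $y\sim0$ by~\eqref{eq:psi}.

\emph{Step 2.} Define $F_0=z^n$ and $F_{u+1}=w\varphi_{p^u}(F_u)$ in $D_\infty$. By (B), $F_u$ is a
unit multiple of $f_u$, so it lies in $\N^{\geq p^u}D_\infty$. The analogous recursion in $B$,
$\xi_{u+1}=\varphi(\xi_u)/\varphi(d)^{p^u}$, gives the elements
\[
  \xi_u=z^{np^u}\Big/\prod_{r=1}^u\varphi^r(d)^{p^{u-r}} .
\]
We show that $y\sim0$ for all $y\in A_\infty\cap(\xi_{j+1}A_\infty+p^sB)$.

Let $a\in A_\infty$. For $u\geq j+1$ we have $p^u>m$, so $aF_u\in\N^{\geq m}D_\infty$ and
$\Phi(aF_u)=\varphi(a)\varphi(d)^{p^u-m}F_{u+1}$. Hence $\sum_{l\geq0}\Phi^l(aF_{j+1})$ converges in
$\N^{\geq m}D_\infty$. Applying $1-\Phi$ shows that $aF_{j+1}\sim0$.

For $u\leq j$ we have $p^u\leq m$. The element $d^{m-p^u}\varphi^{-1}(a)F_u$ then lies in
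$\N^{\geq m}D_\infty$, and $\Phi$ sends it to $aF_{u+1}$. Thus
\[
  aF_{u+1}\sim d^{m-p^u}\varphi^{-1}(a)F_u,\qquad\text{while in $B$}\qquad
  \Psi(a\xi_{u+1})=d^{m-p^u}\varphi^{-1}(a)\xi_u .
\]
Apply these two formulas for $u=j,\ldots,0$. Since $F_0=z^n=\xi_0$, we find that
$\Psi^{j+1}(a\xi_{j+1})$ lies in $A_\infty$ and that $\Psi^{j+1}(a\xi_{j+1})\sim aF_{j+1}\sim0$.

Now let $y\in A_\infty$ be congruent to $a\xi_{j+1}$ modulo $p^sB$. Then
$\Psi^{j+1}(y)\equiv\Psi^{j+1}(a\xi_{j+1})$ modulo $p^sA_\infty$, and~\eqref{eq:psi} gives $y\sim0$.

\emph{Step 3.} Put $T=pz^{-ep^{j+1}}$. For $1\leq r\leq j+1$,
\[
  \varphi^r(d)=-\varphi^r(UV)\,z^{ep^r}\bigl(1-\varphi^r(U)^{-1}z^{e(p^{j+1}-p^r)}\,T\bigr).
\]
Inverting these factors as power series in $T$ gives
\[
  \xi_{j+1}=z^{p^{j+1}(n-(j+1)e)}\sum_{l\geq0}c_lT^l,\qquad c_l\in A .
\]
When the coefficients are reduced modulo $z$, only the factor with $r=j+1$ still involves $T$, and it
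occurs to the first power. So every $c_l$ is a unit.

By hypothesis and~\eqref{eq:threshold}, the integer $p^{j+1}(n-(s+j)e)$ is less than $me'$. Hence
$\kappa=me'-1-p^{j+1}(n-(s+j)e)\geq0$. For $a\in A_\infty$ we have, modulo $p^sB$,
\[
  a\,c_{s-1}^{-1}z^\kappa\,\xi_{j+1}\equiv p^{s-1}z^{me'-1}a
  +\sum_{l=0}^{s-2}a\,c_{s-1}^{-1}c_l\,p^lz^{me'-1+(s-1-l)ep^{j+1}} .
\]
The right side lies in $A_\infty$, so it is $\sim0$ by Step 2. Each term of the sum lies in $\fM_1$,
because $(s-1-l)e(p^{j+1}-1)\geq e\geq2$. By Step 1, we conclude that $p^{s-1}z^{me'-1}a\sim0$.
\end{proof}

\subsection{The transfer}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
For $R$ and $R_\infty$, the cyclotomic trace with coefficients in $\bZ/p^s$ is an isomorphism in
non-negative degrees, by rigidity~\cite{CMM} and the case of $\bF_q$. The syntomic cohomology of both
rings lies in degrees $0,1,2$. So the motivic filtration identifies $\K_{2m-1}(-;\bZ/p^s)$ with
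$\H^1(\bZ/p^s(m))$ for both, and the same holds modulo $p$.

Regard the class $\alpha$ of Lemma~\ref{lem:symbol} as an element of $\K_{2m-1}(R;\bZ/p)$. We use only
that $\K$-theory with coefficients is a module over integral $\K$-theory, so $p=2$ is allowed. The
product $\alpha\cdot\{1-\varpi\}\in\K_{2m}(R;\bZ/p)$ has motivic filtration at least $m+1$. It is
therefore the image of
\[
  \alpha\cdot[1-\varpi]\in\H^2(\bF_p(i)(R))=\K_{2m}(R)/p,
\]
up to a unit. By Lemma~\ref{lem:symbol}(a), Proposition~\ref{prop:etale}, and Theorem~\ref{thm:surj},
it is the reduction of a generator $g$ of the cyclic group $\K_{2m}(R)$.

Let $\iota\colon\K(-;\bZ/p)\to\K(-;\bZ/p^s)$ be induced by multiplication by $p^{s-1}$ on
coefficients. By Lemma~\ref{lem:symbol}(b) and Proposition~\ref{prop:perfect}, $\iota(\alpha)$ vanishes
in $\K_{2m-1}(R_\infty;\bZ/p^s)$. Since $\K$-theory commutes with filtered colimits, it already
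vanishes over some $R_r$. The norm of the unit $1-X\in R_r$ is $1-\varpi$, so the projection formula
gives
\[
  \iota(\alpha)\cdot\{1-\varpi\}
  =\mathrm{Nm}_{R_r/R}\bigl(\iota(\alpha)|_{R_r}\cdot\{1-X\}\bigr)=0\quad\text{in }\K_{2m}(R;\bZ/p^s).
\]
The left side is the reduction of $p^{s-1}g$. Since $\K_{2m}(R)/p^s$ injects into
$\K_{2m}(R;\bZ/p^s)$, we get $p^{s-1}g\in p^s\K_{2m}(R)$. As $g$ generates a finite $p$-group, this
forces $p^{s-1}g=0$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

The field $K$ is again arbitrary.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:reductions} and~\ref{prop:etale} and Theorem~\ref{thm:surj}, $\K_{2m}(R)$ is
a quotient of $\K_{2m}(\cO;\bZ_p)\cong\bZ/p^{\omega(m)}$. Say its order is $p^t$, so that
$t\leq\omega(m)$. Put $s_0=\max\{0,\lfloor\frac ne-c(m)\rfloor\}$. Theorem~\ref{thm:upper} with
$s=s_0+1$ gives $t\leq s_0$. If $s=\min\{\omega(m),s_0\}$ is positive, Theorem~\ref{thm:lower} gives
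$t\geq s$. Hence $t=\min\{\omega(m),s_0\}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:vanishing}]
We have $\omega(m)\geq1$ exactly when $[K(\mu_p):K]$ divides $m$. By the definition of $c(m)$ as a
minimum, $\frac ne\geq1+c(m)$ exactly when $m\leq(p-1)p^l(\frac ne-1-l)$ for some $l\geq0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:orders}]
The prime-to-$p$ part of $\K_{2i-1}(R)$ has order $q^i-1$ by~\cite[Cor.~2.3]{AKN} and~\cite{Q}. The
$p$-part has order $q^{i(n-1)}\,|\K_{2i-2}(R)|$ by~\cite[Prop.~1.5]{AKN}. Now apply
Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:zpn}]
The cyclotomic character of $\bQ_p$ is onto $\bZ_p^\times$. So $\omega_{\bQ_p}(m)=0$ if $p-1\nmid m$,
and otherwise it has the stated value. For $m=(p-1)a$ we have
\[
  \lfloor n-c(m)\rfloor=n-\min_{l\geq0}\bigl(l+\lceil a/p^l\rceil\bigr).
\]
Put $l_0=\lceil\log_pa\rceil$. For $l\geq l_0$, the expression being minimized is $l+1$. For
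$l=l_0-r$ with $r\geq1$, it is at least $l_0-r+p^{r-1}+1\geq l_0+1$. So the minimum is $l_0+1$.
\end{proof}

\end{document}
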